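\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\EndPf}{\hfill$\square$\medskip}

\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{\bf Lower bounds on the number of weighted least squares solves for $\ell_p$ regression and generalized linear models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for $\ell_p$ regression, generalized linear models and linear programming are often measured by how many weighted least squares problems they solve. The best worst-case guarantees are polynomial in the size of the problem, and it has been open whether a better choice of weights could improve them. We prove two lower bounds that hold for every adaptive, randomized choice of weights, with solves of high but finite accuracy. The first concerns iteratively reweighted least squares and its variants. With $m$ observations and $1\le p\le\infty$, $p\ne2$, these methods need $\tilde\Omega(m^{|p-2|/(2p+|p-2|)})$ solves for a constant-factor approximation. This is the exponent of the known algorithms for every such $p$, including $1/3$ at $p=1$ and $p=\infty$. The second bound also allows arbitrary right-hand sides, matrix--vector products and row sampling. It shows that $\ell_\infty$ regression in $d$ variables needs $\Omega(d^{1/4})$ queries, against a known upper bound of $\tilde O(d^{1/3})$. Up to a logarithmic factor, the second bound extends to logistic regression, Poisson regression and linear programming.
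\end{abstract}

\section{Introduction}

Many regression models are fitted by solving one weighted least squares problem after another. For instance, logistic and Poisson regression are fitted by Fisher scoring \citep{nelder1972}, and a minimax fit can be computed by repeatedly raising the weights of large residuals \citep{lawson1961}. Interior point methods for linear programming have the same form. In each case the solves dominate the cost. The designer of an algorithm therefore tries to choose weights so that few solves are needed.

Much progress has been made on this task. For maximum flow, \citet{christiano2011} reduced the number of solves to $\tilde O(m^{1/3})$, where $m$ is the number of rows and $\tilde O$ hides logarithmic factors. \citet{chin2013} extended the method to regression, and \citet{ene2019} obtained the same exponent for $\ell_1$ and $\ell_\infty$ regression by a plain reweighting scheme. For $1<p<\infty$, \citet{bubeck2018} needed $\tilde O(m^{|1/2-1/p|})$ solves, and \citet{adil2019} lowered the exponent to $|p-2|/(2p+|p-2|)$. \citet{carmon2020ball} reached $m^{1/3}$ for $\ell_\infty$ regression by accelerating Newton's method. Weights computed from random sketches allow $m$ to be replaced by the number of variables $d$. This gives $\tilde O(\sqrt d)$ solves for linear programming \citep{lee2014} and $\tilde O(d^{1/3})$ for constant-factor $\ell_\infty$ regression \citep{jambulapati2022}.

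By contrast, little is known about how many solves are necessary. Hard examples exist for particular schemes \citep{christiano2011} and for methods that follow a central path \citep{allamigeon2022}, but they leave other choices of weights open. The closest general results are lower bounds for ball and proximal oracles \citep{carmon2020ball,adil2024}. These apply to an abstract convex function and a fixed norm, whereas an algorithm that chooses weights changes the norm at every step. Lower bounds for matrix--vector queries \citep{simchowitz2018,braverman2020,kornowski2025} do not apply directly either, since one solve can do the work of many products. We know of no earlier bound that covers all choices of weights, or that excludes a polylogarithmic number of solves.

In this paper, we give two such bounds. The first shows that no rule for reweighting improves the exponent $|p-2|/(2p+|p-2|)$, for any $p$. The second allows the algorithm to sketch and sample the design matrix as well, and shows that $\ell_\infty$ regression still needs $\Omega(d^{1/4})$ queries. In this larger class we do not determine the exact exponent. We define the two classes of algorithms, state the bounds, and apply the second to generalized linear models. All proofs are in the Supplementary Text.

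\section{Two classes of algorithms}

\subsection{Motivation and intuition}

Let $A$ be an $m\times d$ design matrix of full column rank and let $b\in\R^m$. The goal is to find $\beta$ with $\|A\beta-b\|_p$ close to
\[
\OPT_p:=\min_{\beta}\|A\beta-b\|_p .
\]
The algorithm knows $b$ and learns about $A$ through its queries.

To see why many solves may be needed, take $p=\infty$ and consider a chain of unknowns $u_1,\dots,u_n$, with $u_0=1$. Each difference $u_{t-1}-u_t$ is one residual, which we call a link. Each $u_t/\sqrt k$ is also a residual, repeated $k$ times. The choice $u_t\equiv1$ has largest residual $1/\sqrt k$. A choice that has returned to zero by the end of the chain has a residual of at least $1/n$. So a good fit must reach the end when $k\gg n^2$, and this requires only about $m=n^3$ rows.

With equal weights, the least squares fit decays geometrically along the chain. To carry the fit further, an algorithm must give the links more weight than the repeated rows. It can do so for links it has already seen. An unseen link is just one of many unseen rows, and it is unlikely to receive much more than their average weight. Each solve therefore advances only a short way.

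A random right-hand side defeats this example, because it exposes the correlation between neighbouring links. For our second bound, we spread each link thinly over many rows and hide these among Gaussian rows. The thinning costs a factor $\sqrt n$ in the size of the residuals, which turns the exponent $1/3$ into $1/4$.

\subsection{Definition and interpretation}

For weights $w\in(0,\infty)^m$, write $W=\operatorname{diag}(w)$ and $\|r\|_w^2=\sum_iw_ir_i^2$. A \emph{solve} takes $w$ and $h\in\R^d$ and approximates $\beta=(A'WA)^{-1}h$. The choice $h=A'Wy$ gives the weighted least squares fit to a working response $y$. We use the usual guarantee for a linear system solver.

\begin{assumption}\label{as:solver}
For a fixed $\delta\in(0,1/2]$, every solve returns a vector $\tilde\beta$ with
\[
\|A(\tilde\beta-\beta)\|_w\le\delta\,\|A\beta\|_w .
\]
\end{assumption}

We call such a solver \emph{$\delta$-accurate}. It may be randomized, and an algorithm must work with every $\delta$-accurate solver. Our bounds depend on $\delta$ only through $\log(1/\delta)$. The weights may be arbitrarily large or small.

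A \emph{reweighting algorithm} submits $w$ and a working response $y$ at each query, and receives $\tilde\beta$ and the fitted values $A\tilde\beta$. Call a row \emph{active} if $b$, or an earlier vector of fitted values, is nonzero there. The only restriction is on $y$.

\begin{assumption}\label{as:response}
Each working response of a reweighting algorithm vanishes on the rows that are not active.
\end{assumption}

Classical iteratively reweighted least squares has $y=b$ and satisfies this assumption. So does any method that builds $y_i$ from the residuals of row $i$ and returns zero while these are zero. Examples are Newton's method for a symmetric loss, iterative refinement, and their versions with momentum. The assumption resembles the zero-respecting condition of \citet{carmon2020stat}. Here, however, the weights on all rows and the final output are unrestricted.

An \emph{unrestricted algorithm} may use any of the following as one query:
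\begin{enumerate}
\item a solve with arbitrary $w$ and $h$;
\item a product $A\beta$ or $A'y$ with an arbitrary vector;
\item a reading of up to $d^{17}$ rows of $A$, chosen by the algorithm.
\end{enumerate}
This class includes methods based on sketches, estimated leverage scores and row sampling. Algorithms of both classes may be adaptive and randomized, and may use unlimited computation between queries.

\section{Lower bounds}

\subsection{Reweighting algorithms}

Our first result gives the approximation factor that remains after $N$ solves.

\begin{theorem}\label{thm:irls}
There is an absolute constant $c>0$ with the following property. Fix $m,N\ge1$, $\delta\in(0,1/2]$ and $p\in[1,\infty]$ with $p\ne2$, and put $\rho=|1/2-1/p|$. There are a random problem $(A,b)$ with $m$ rows and a $\delta$-accurate solver such that every reweighting algorithm making $N$ queries returns $\hat\beta$ with
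\[
\|A\hat\beta-b\|_p\ \ge\ c\,\frac{m^{\rho}}{\{N\log(1/\delta)\}^{1+\rho}}\ \OPT_p
\]
with probability at least $0.9$. Moreover, $\OPT_p>0$.
\end{theorem}

One unweighted solve achieves a factor of order $m^\rho$. The theorem says that further solves reduce this factor no faster than $N^{-(1+\rho)}$, however the weights are chosen. Since $\rho/(1+\rho)=|p-2|/(2p+|p-2|)$, we obtain a bound on the number of solves.

\begin{corollary}\label{cor:irls}
A reweighting algorithm that achieves a fixed approximation factor on every problem with $m$ rows, with probability at least $1/2$, needs
\[
\Omega\!\left(\frac{m^{|p-2|/(2p+|p-2|)}}{\log(1/\delta)}\right)
\]
solves. The exponent is $1/3$ at $p=1$ and $p=\infty$.
\end{corollary}

\subsection{Unrestricted algorithms}

Our second result removes Assumption~\ref{as:response}.

\begin{theorem}\label{thm:general}
There are absolute constants $c>0$ and $d_0$ with the following property. Fix $d\ge d_0$, $N\ge1$ and $\delta\in(0,1/2]$, and put $\Lambda=1+\log(1/\delta)/\log d$. There are a random problem $(A,b)$ with $d$ columns and $d^{28}+1$ rows and a $\delta$-accurate solver such that every unrestricted algorithm making $N$ queries returns $\hat\beta$ with
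\[
\|A\hat\beta-b\|_\infty\ \ge\ c\,\frac{\sqrt d}{(N\Lambda+\log d)^2}\ \OPT_\infty
\]
with probability at least $1-d^{-1/2}$. Moreover, $\OPT_\infty>0$ almost surely.
\end{theorem}

The factor $\Lambda$ is bounded when the solver has polynomially small error. No logarithm is then lost.

\begin{corollary}\label{cor:general}
Fix $K$ and suppose that $\delta\ge d^{-K}$. An unrestricted algorithm that achieves a fixed approximation factor for $\ell_\infty$ regression, with probability at least $1/2$, needs $\Omega(d^{1/4})$ queries. With $d^{o(1)}$ queries, its worst-case approximation factor is at least $d^{1/2-o(1)}$.
\end{corollary}

The proof has two parts. We first replace each solve by a few matrix--vector products and a large sample of rows. We then show that products and samples uncover a hidden chain at a rate of at most one link per product.

\subsection{Connection to known algorithms}

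Table~\ref{tab:compare} sets our bounds beside the known guarantees. Those guarantees are stated for exact or highly accurate solves. We quote them for comparison, and our proofs do not use them.

\begin{table}[ht]
\centering
\caption{Number of solves for a constant-factor approximation, without logarithmic factors or constants depending on $p$. The first two lower bounds are for reweighting algorithms, and the third is for unrestricted algorithms.}
\label{tab:compare}
\smallskip
\begin{tabular}{llll}
\toprule
\textbf{Problem} & \textbf{Upper bound} & \textbf{Source} & \textbf{Lower bound}\\
\midrule
$\ell_1$, $\ell_\infty$ & $m^{1/3}$ & \citet{ene2019} & $m^{1/3}$\\[3pt]
$\ell_p$, $1<p<\infty$ & $m^{\frac{|p-2|}{2p+|p-2|}}$ & \citet{adil2019} & $m^{\frac{|p-2|}{2p+|p-2|}}$\\[3pt]
$\ell_\infty$ & $d^{1/3}$ & \citet{jambulapati2022} & $d^{1/4}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Case study: generalized linear models}

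In a generalized linear model, a step of Fisher scoring costs one solve and two products. The same is true of Newton's method, with or without damping. Theorem~\ref{thm:general} therefore limits every method of this kind.

\begin{corollary}\label{cor:glm}
Fix $K$ and suppose that $\delta\ge d^{-K}$. Each of the following tasks, with $d$ variables and $O(d^{28})$ rows, requires $\Omega(d^{1/4}/\sqrt{\log d})$ queries from an unrestricted algorithm that succeeds with probability at least $1/2$:
\begin{enumerate}
\item maximizing a logistic regression log-likelihood with known offsets, to within an additive error of $1$;
\item the same task for Poisson regression with a log link;
\item finding a point that satisfies a strictly feasible system of linear inequalities.
\end{enumerate}
\end{corollary}

The maximum likelihood estimate exists in both regression examples, so the difficulty does not come from separation. Nor does it come from a poor choice of coordinates, since a solve is invariant under linear changes of $\beta$. It comes from having to discover which rows deserve large weights.

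\section{Conclusion}

We proved lower bounds on the number of weighted least squares solves that hold for every choice of weights. For reweighting algorithms, the bound has the same exponent as the known algorithms for every $p$. For unrestricted algorithms, it rules out any subpolynomial number of solves for $\ell_\infty$ regression, logistic regression, Poisson regression and linear programming.

These results have limits. In the unrestricted class, we leave a gap between $d^{1/4}$ and $d^{1/3}$. The hard problems in that class have $d^{28}+1$ rows, a number that we did not optimize, so the bound is informative mainly as a function of $d$. Both theorems use the finite accuracy of the solver. They remain polynomial when $\log(1/\delta)$ is subpolynomial, but they say nothing about exact real arithmetic. Finally, they count queries. They do not bound the running time of methods that process every entry of $A$ in other ways, such as combinatorial algorithms for network flow.

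\newpage
\begin{center}
{\large\bf Supplementary Text}
\end{center}
\appendix
\renewcommand{\thelemma}{S\arabic{lemma}}
\renewcommand{\theequation}{S\arabic{equation}}
\setcounter{equation}{0}

Logarithms are natural, and $|\cdot|$ is the Euclidean norm of a vector. All procedures are assumed measurable.

\section{Proof of Theorem~\ref{thm:irls}}

Chains of this kind are classical in lower bounds for first-order methods \citep{nesterov2004}. The point to be shown here is that weights cannot shorten the chain.

\subsection{The hard problem}

Put
\[
J=\lceil5\log(5/\delta^2)\rceil,\qquad n=40NJ+6,\qquad k=\lfloor m/n\rfloor-1 .
\]
Then $n\le CN\log(1/\delta)$ for an absolute constant $C$. If $m<3n$, the factor in the theorem is at most $1$ for small $c$, and there is nothing to prove. So assume $m\ge3n$, which gives $k\ge2$ and $k\ge m/(3n)$.

Draw independent uniform signs $\sigma_1,\dots,\sigma_n$. The coefficient vector contains $\beta_1,\dots,\beta_n$, and we write $u_t=\sigma_t\beta_t$. When $p<2$, it also contains variables $v_{t,j}$ for $1\le t\le n$ and $1\le j<k$, and we set $v_{t,0}=v_{t,k}=0$. The rows form $n$ groups. Group $t$ has one \emph{single} row and $k$ \emph{bulk} rows, with the following residuals, where $u_0=1$:
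\begin{center}
\begin{tabular}{lll}
\toprule
 & \textbf{Single row} & \textbf{Bulk row $j=1,\dots,k$}\\
\midrule
$p>2$ & $u_{t-1}-u_t$ & $u_t/\sqrt k$\\
$p<2$ & $u_t$ & $(u_{t-1}-u_t)/\sqrt k+v_{t,j}-v_{t,j-1}$\\
\bottomrule
\end{tabular}
\end{center}
These $n(k+1)$ rows are placed in uniformly random order, independently of the signs. We append zero rows, with $b_i=0$, to reach $m$ rows. The matrix $A$ has full column rank, and $b$ is supported on group $1$. The residuals cannot all vanish, so $\OPT_p>0$.

Our first lemma says that a good fit must get every sign right.

\begin{lemma}\label{lem:gap}
If $u_t\le0$ for some $t$, then $\|A\beta-b\|_p\ge(k^\rho/n)\OPT_p$.
\end{lemma}

\noindent\textbf{Proof.} Let $p>2$. The choice $u_s\equiv1$ shows that $\OPT_p\le(nk)^{1/p}/\sqrt k$. If $u_t\le0$, the single residuals of groups $1,\dots,t$ sum to at least $1$. By H\"older's inequality, their $\ell_p$ norm is at least $n^{1/p-1}$. The ratio of these two bounds is $k^{1/2-1/p}/n$.

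Let $p<2$. The choice $u_s\equiv1$, $v=0$ shows that $\OPT_p\le n^{1/p}$. If $u_t\le0$, the bulk residuals of groups $1,\dots,t$ sum to at least $\sqrt k$. Their $\ell_p$ norm is then at least $\sqrt k\,(nk)^{1/p-1}$. The ratio is $k^{1/p-1/2}/n$. \EndPf

\subsection{Decay of a weighted fit}

Fix weights $w$. For each group, define two positive numbers $c_t$ and $\lambda_t$ as follows.
\begin{itemize}
\item If $p>2$, then $c_t$ is the weight of the single row, and $\lambda_t$ is the arithmetic mean of the bulk weights.
\item If $p<2$, then $\lambda_t$ is the weight of the single row, and $c_t$ is the harmonic mean of the bulk weights.
\end{itemize}
For $t\ge2$, the contribution of group $t$ to $\|A\beta\|_w^2$ is
\begin{equation}\label{eq:energy}
c_t(u_{t-1}-u_t)^2+\lambda_tu_t^2 ,
\end{equation}
after minimizing over $v_{t,\cdot}$ when $p<2$. Indeed, in that case the bulk values range over all vectors with sum $\sqrt k(u_{t-1}-u_t)$, and the minimum follows from the Cauchy--Schwarz inequality. We call group $t$ \emph{weak} if $c_t\le4\lambda_t$.

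\begin{lemma}\label{lem:weak}
Fix $k+1$ positive weights. If the single row receives one of them uniformly at random and the bulk rows receive the others, the group is weak with probability at least $1/2$.
\end{lemma}

\noindent\textbf{Proof.} Consider $k+1$ positive numbers with sum $\Sigma$. At least half of them are at most $2\Sigma/(k+1)$. If $a$ is one of these, the mean of the other $k$ is
\[
\frac{\Sigma-a}{k}\ge\frac{k-1}{2k}\,a\ge\frac a4 .
\]
Apply this to the weights when $p>2$, and to their reciprocals when $p<2$. \EndPf

Let $\mathcal Z_t$ be the subspace on which $\beta_s=0$ for $s\ge t$ and $v_{s,\cdot}=0$ for $s>t$. On $\mathcal Z_t$, the fitted values vanish outside groups $1,\dots,t$.

\begin{lemma}\label{lem:truncate}
Let $f\ge1$, and let $y$ vanish outside groups $1,\dots,f$. Suppose that $t$ is the $J$-th weak group after group $f$. Then the minimizer of $\|A\beta-y\|_w$ over $\mathcal Z_t$ is a $\delta$-accurate answer to the query $(w,y)$.
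\end{lemma}

\noindent\textbf{Proof.} Let $\beta$ be the unconstrained minimizer. The variables with index above $f$ occur only in groups above $f$, where $y=0$. Given $u_f$, they therefore minimize the sum of \eqref{eq:energy} over these groups.

For $s\ge f$, let $E_s$ be the contribution of the groups above $s$ to $\|A\beta\|_w^2$. Minimizing backwards from the last group gives $E_s=K_su_s^2$, where $K_n=0$ and, for $s>f$,
\[
u_s=\frac{c_s}{c_s+\lambda_s+K_s}\,u_{s-1},\qquad
K_{s-1}=\frac{c_s(\lambda_s+K_s)}{c_s+\lambda_s+K_s}.
\]
It follows that
\begin{equation}\label{eq:decay}
(\lambda_s+K_s)u_s^2=\frac{c_s}{c_s+\lambda_s+K_s}\,E_{s-1}.
\end{equation}
Thus $E_s\le E_{s-1}$ for all $s>f$, and $E_s\le\frac45E_{s-1}$ when group $s$ is weak. In particular,
\[
E_{t-1}\le(4/5)^{J-1}\|A\beta\|_w^2 .
\]

Define a vector $e$ that agrees with $\beta$ in the coordinates $\beta_s$ for $s\ge t$ and $v_{s,\cdot}$ for $s>t$. When $p<2$, choose its coordinates $v_{t,\cdot}$ to minimize the contribution of group $t$ to $\|Ae\|_w^2$. Set all its other coordinates to zero. Then $\beta-e\in\mathcal Z_t$. By \eqref{eq:energy} and \eqref{eq:decay},
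\[
\|Ae\|_w^2=(c_t+\lambda_t+K_t)u_t^2=\frac{c_t}{\lambda_t+K_t}\,E_{t-1}\le4E_{t-1}\le5(4/5)^J\|A\beta\|_w^2 .
\]
Our choice of $J$ makes the right side at most $\delta^2\|A\beta\|_w^2$. Finally, the minimizer over $\mathcal Z_t$ is the projection of $\beta$ onto $\mathcal Z_t$ in the norm $\|A\,\cdot\,\|_w$. Its error is therefore no larger than that of $\beta-e$. \EndPf

\subsection{The solver and the end of the proof}

To \emph{open} group $t$ means to tell the algorithm $\sigma_t$ and the position of each row of the group. This extra information can only help. We open group $1$ before the first query.

At each query, the solver opens further groups in order until it has found $J$ weak ones among them. It then returns the minimizer in Lemma~\ref{lem:truncate}. If it runs out of groups, it returns the exact solution. By induction, all active rows lie in opened groups. Assumption~\ref{as:response} and Lemma~\ref{lem:truncate} then show that the solver is $\delta$-accurate.

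Each answer is a function of the query and of the groups opened so far. Given this information and the algorithm's random seed, the remaining rows are still in uniformly random order, and the remaining signs are still independent and uniform. Condition also on the set of positions occupied by the next group. Its single row is uniform in this set, so the group is weak with probability at least $1/2$ by Lemma~\ref{lem:weak}. Each query therefore opens at most $2J$ groups in expectation.

By Markov's inequality, with probability at least $19/20$ the $N$ queries open at most $40NJ$ groups. At least five signs are then unseen. Conditionally on what has been seen, the probability that $\sigma_t\hat\beta_t>0$ for all unseen $t$ is at most $1/32$. So Lemma~\ref{lem:gap} applies to $\hat\beta$ with probability at least $1-1/20-1/32>0.9$. The resulting factor is
\[
\frac{k^\rho}{n}\ge\frac{m^\rho}{3^\rho n^{1+\rho}} .
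\]
Since $\rho\le1/2$ and $n\le CN\log(1/\delta)$, this proves the theorem. Corollary~\ref{cor:irls} follows by solving for $N$. \EndPf

\section{Proof of Theorem~\ref{thm:general}}

Throughout, $d$ is larger than an absolute constant, $n=d^{28}$ and $m=n+1$. We use two standard facts. First, the Chernoff bound gives
\begin{equation}\label{eq:chi}
\PR(\chi^2_k>4k)\le e^{-0.8k}.
\end{equation}
Second, the least singular value of a $k\times l$ standard Gaussian matrix with $k\ge l$ is at least $\sqrt k-\sqrt l-s$ with probability at least $1-e^{-s^2/2}$ \citep[Theorem II.13]{davidson2001}.

It is convenient to work with a simpler type of query. In one \emph{round}, a procedure names one \emph{right vector} $z\in\R^d$ and a finite set of \emph{left vectors} $y\in\R^m$. It receives $Az$ and all the products $A'y$. Reading row $i$ corresponds to the left vector $e_i$.

\subsection{Replacing a solve by a few rounds}

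The next lemma combines leverage score sampling \citep{spielman2011} with the uniform sampling argument of \citet{cohen2015}. We give the short proof that our parameters allow. Put $J=\lceil2\log(1/\delta)/\log d\rceil$.

\begin{lemma}\label{lem:simulate}
There is a randomized procedure that, given $(w,h)$, uses at most $5+2J$ rounds, each with at most $6d^{17}$ left vectors. If every $d$ rows of $A$ are linearly independent, it returns a $\delta$-accurate solution with probability at least $1-2/d$.
\end{lemma}

\noindent\textbf{Proof.} Let $a_i$ be the $i$-th row of $A$, written as a column. Put
\[
r_i=\sqrt{w_i}\,a_i,\qquad H=\sum_ir_ir_i',\qquad \tau_i=r_i'H^{-1}r_i ,
\]
so that $\sum_i\tau_i=d$. The procedure has four steps. It returns $0$ if a matrix that it must invert is singular.

\emph{Step 1 (one round).} Read a uniformly random set $S$ of $k=d^{17}$ rows, and form $H_S=\sum_{i\in S}r_ir_i'$. For $i\notin S$, put $\ell_i=r_i'H_S^{-1}r_i$. Since $H_S\preceq H$, we have $\ell_i\ge\tau_i$. The leverage of row $i$ within $S\cup\{i\}$ is $\ell_i/(1+\ell_i)\ge\min(1,\ell_i)/2$. The leverages within any set of $k+1$ rows sum to $d$. By exchangeability,
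\begin{equation}\label{eq:uniform}
\E\sum_{i\notin S}\min(1,\ell_i)\le\frac{2(m-k)d}{k+1}\le2d^{12}.
\end{equation}

\emph{Step 2 (three rounds).} Draw independent $\zeta_1,\zeta_2,\zeta_3\sim N(0,H_S^{-1})$ and obtain the products $A\zeta_j$. For $i\notin S$, compute
\[
\tilde\ell_i=\sum_{j=1}^3(r_i'\zeta_j)^2,\qquad \pi_i=\min(1,d^4\tilde\ell_i).
\]
Given $S$, the ratio $\tilde\ell_i/\ell_i$ has the $\chi^2_3$ distribution. It has mean $3$, and its reciprocal has mean $1$.

\emph{Step 3 (one round).} Select each $i\notin S$ independently with probability $\pi_i$. We have $\E[\pi_i\mid S]\le3d^4\min(1,\ell_i)$. By \eqref{eq:uniform}, at most $6d^{16}$ rows are selected in expectation. If more than $6d^{17}$ are selected, return $0$; this has probability at most $1/d$. Otherwise read them. Put
\[
\tilde H=H_S+\sum_{i\text{ selected}}\pi_i^{-1}r_ir_i' .
\]
Given $S$ and the $\zeta_j$, this is an unbiased estimate of $H$ with independent terms. Since $(1-\pi_i)/\pi_i\le1/(d^4\tilde\ell_i)$,
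\[
\E\big\|H^{-1/2}\tilde HH^{-1/2}-I\big\|_F^2
=\E\sum_{i\notin S}\tau_i^2\,\frac{1-\pi_i}{\pi_i}
\le\E\sum_{i\notin S}\frac{\tau_i^2}{d^4\ell_i}\le d^{-3}.
\]
So this Frobenius norm is at most $1/d$ with probability at least $1-1/d$.

\emph{Step 4 ($2J$ rounds).} Starting from $z_0=0$, iterate
\[
z_{j+1}=z_j+\tilde H^{-1}(h-A'WAz_j).
\]
Each iteration uses two rounds. When the bound in Step 3 holds, each iteration multiplies the error in the norm $\|A\,\cdot\,\|_w$ by at most $1/(d-1)\le d^{-1/2}$. Hence $z_J$ is $\delta$-accurate. \EndPf

\subsection{Hiding one shifted row}

We next show that rounds cannot detect a shift in one random row, provided that the right vectors are nearly orthogonal to the shift. The proof uses the second moment method for sparse mixtures \citep{ingster1997}, with truncated likelihood ratios for adaptive queries in the manner of \citet{simchowitz2018}.

Write $V_j$ and $Y_j$ for the spans of the right and left vectors of the first $j$ rounds. Write $\Pi_{V_j}$ and $\Pi_{Y_j}$ for the orthogonal projections onto them. The \emph{transcript} is the list of answers.

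\begin{lemma}\label{lem:hide}
Fix an $n\times d$ matrix $D$ and a vector $\mu\in\R^d$ with $|\mu|^2\le d$. Let $G$ be an $n\times d$ standard Gaussian matrix, and let $I$ be uniform on $\{1,\dots,n\}$ and independent of $G$. Consider a deterministic procedure with boundedly many rounds. Suppose that it uses at most $d^{18}$ left vectors in total and always satisfies $|\Pi_{V_j}\mu|^2\le\log d$. Then its transcripts on $G+D$ and on $G+D+e_I\mu'$ are within total variation distance $3d^{-2}$.
\end{lemma}

\noindent\textbf{Proof.} Since $D$ is fixed, its contribution can be subtracted from every answer. We may therefore take $D=0$. Write $X$ for the queried matrix, and give matrices the Frobenius inner product. The first $j$ answers are equivalent to the orthogonal projection
\[
P_jX=X\Pi_{V_j}+\Pi_{Y_j}X(I_d-\Pi_{V_j}).
\]
For $M_i=e_i\mu'$, we have
\begin{equation}\label{eq:inner}
\langle P_jM_i,M_{i'}\rangle=\mathbf 1\{i=i'\}\,|\Pi_{V_j}\mu|^2+(\Pi_{Y_j})_{ii'}\,|\mu-\Pi_{V_j}\mu|^2 .
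\end{equation}

The difference $\Delta_j=P_j-P_{j-1}$ is an orthogonal projection determined by the first $j-1$ answers. Suppose that $X=G+M$ for a fixed $M$. By induction on $j$, the unobserved part $G-P_{j-1}G$ is conditionally standard Gaussian on the kernel of $P_{j-1}$. So, given the past, $\Delta_jX$ is Gaussian on the range of $\Delta_j$, with mean $\Delta_jM$ and identity covariance. Let $\PR_0$ and $\PR_i$ be the laws of the transcript when $M=0$ and $M=M_i$.

Call row $i$ \emph{exposed} at round $j$ if $(\Pi_{Y_j})_{ii}>d^{-5}$. This is known before the $j$-th answer, and an exposed row stays exposed. Let $\xi_{ij}$ indicate that row $i$ is not exposed at round $j$, and define
\[
L_i=\exp\sum_j\xi_{ij}\Big\{\langle\Delta_jM_i,X\rangle-\tfrac12\|\Delta_jM_i\|_F^2\Big\}.
\]
This is the final value of an exponential martingale under $\PR_0$, so $\tilde\PR_i=L_i\PR_0$ is a probability measure. It agrees with $\PR_i$ on the event that row $i$ is never exposed. Writing $B_i$ for the complementary event, we get
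\begin{equation}\label{eq:couple}
\TV(\PR_i,\tilde\PR_i)\le\tilde\PR_i(B_i).
\end{equation}

The product $L_iL_{i'}$ equals another exponential martingale of mean one, multiplied by
\[
\exp\sum_j\xi_{ij}\xi_{i'j}\langle\Delta_jM_i,M_{i'}\rangle=\exp\langle P_sM_i,M_{i'}\rangle .
\]
Here $s$ is the last round at which neither row is exposed, with $P_0=0$. At that round $|(\Pi_{Y_s})_{ii'}|\le d^{-5}$, because $\Pi_{Y_s}$ is positive semidefinite. By \eqref{eq:inner},
\[
\E_0[L_iL_{i'}]\le e^{d^{-4}}\quad(i\ne i'),\qquad \E_0[L_i^2]\le d\,e^{d^{-4}}\le2d .
\]
The mixture $n^{-1}\sum_i\tilde\PR_i$ therefore has chi-square divergence from $\PR_0$ at most
\[
e^{d^{-4}}(1+d/n)-1\le2d^{-4}.
\]
Its total variation distance from $\PR_0$ is thus at most $d^{-2}$.

Finally, the trace of $\Pi_{Y_j}$ is at most $d^{18}$, so at most $d^{23}$ rows are ever exposed. By the Cauchy--Schwarz inequality,
\[
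\frac1n\sum_i\tilde\PR_i(B_i)\le(2d)^{1/2}\Big\{\frac1n\sum_i\PR_0(B_i)\Big\}^{1/2}\le(2d)^{1/2}d^{-5/2}\le2d^{-2}.
\]
Combining this with \eqref{eq:couple} proves the lemma. \EndPf

\subsection{The hard problem}

Put
\[
Q=N(5+2J),\qquad T=Q+\lceil\log d\rceil,\qquad \theta=\frac{\log d}{8T}\le\frac18 .
\]
Then $Q\le7N\Lambda$ and $T\le8(N\Lambda+\log d)$. If $T>d^{1/4}$, the factor in the theorem is at most $1$ for $c\le1/64$, and there is nothing to prove. So assume $T\le d^{1/4}$.

Draw the following independently:
\begin{itemize}
\item standard Gaussian vectors $g=(g_1,\dots,g_{T+1})$ in $\R^d$;
\item an $n\times d$ standard Gaussian matrix $G$;
\item uniform positions $I_{s,l}\in\{1,\dots,n\}$, for $1\le s\le T$ and $1\le l\le d$.
\end{itemize}
Put $\mu_s=\sqrt\theta\,(g_s-g_{s+1})$. For $0\le t\le T$, let $A^{(t)}$ have $g_1'$ as row $0$, and let its other $n$ rows be
\[
G+\sum_{s=1}^t\sum_{l=1}^de_{I_{s,l}}\mu_s' .
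\]
The hard problem is $A=A^{(T)}$ and $b=e_0$. Chains of hidden random directions go back to \citet{nemirovski1994}. Here, each link is carried by $d$ shifted Gaussian rows.

Almost surely, every $d$ rows of $A$ are linearly independent. In particular, $A\beta=b$ has no solution, so $\OPT_\infty>0$. Note also that $A^{(t)}$ does not involve $g_{t+2},\dots,g_{T+1}$.

Our solver runs the procedure of Lemma~\ref{lem:simulate} with fresh randomness. It returns the result if this is $\delta$-accurate, and returns the exact solution otherwise. It therefore satisfies Assumption~\ref{as:solver}.

Given an algorithm with $N$ queries, replace each solve by the procedure of Lemma~\ref{lem:simulate}. We call the result the \emph{compiled procedure}. It is defined on every matrix and uses at most $Q$ rounds. The total number of its left vectors is at most $6Qd^{17}\le d^{18}$. On $A$, it has the same output as the original algorithm, except with probability at most $2N/d$.

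\subsection{The end of the chain stays hidden}

\begin{lemma}\label{lem:chain}
With probability at least $1-6d^{-0.55}$, the output $\hat\beta$ of the compiled procedure on $A$ satisfies $|g_{T+1}'\hat\beta|\le T|\hat\beta|$.
\end{lemma}

\noindent\textbf{Proof.} Condition on the random seed of the procedure, so that it is deterministic. Let $\mathcal L(t,j)$ be the joint law of $g$ and the first $j$ answers when the matrix is $A^{(t)}$. Define
\[
\varepsilon(t,j)=\TV\{\mathcal L(t,j),\mathcal L(t-1,j)\},
\]
so that $\varepsilon(t,0)=0$. We claim that, for $2\le t\le T$ and $1\le j\le Q$,
\begin{equation}\label{eq:recursion}
\varepsilon(t,j)\le\varepsilon(t-1,j-1)+3d^{-1}+2d^{-0.8}.
\end{equation}

Let $B$ be the event that $|\mu_t|^2>d$ or $|\Pi_{V_j}\mu_t|^2>\log d$. It is determined by $g$ and the first $j-1$ answers. When the matrix is $A^{(t-2)}$, the vector $\mu_t\sim N(0,2\theta I_d)$ is independent of $V_j$, and $V_j$ has dimension at most $T$. By \eqref{eq:chi}, the probability of $B$ is then at most
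\[
\PR(\chi^2_d>4d)+\PR(\chi^2_T>4T)\le2d^{-0.8}.
\]
When the matrix is $A^{(t-1)}$, the probability of $B$ is consequently at most $2d^{-0.8}+\varepsilon(t-1,j-1)$.

Now condition on $g$, which also fixes row $0$. Run the procedure for $j$ rounds, but halt it at once if $|\mu_t|^2>d$. Also halt it just before any round that would make the squared projection of $\mu_t$ on the right vectors exceed $\log d$. We pass from $A^{(t-1)}$ to $A^{(t)}$ by adding the $d$ shifts $e_{I_{t,l}}\mu_t'$ one at a time. At each step, condition on all the other positions and apply Lemma~\ref{lem:hide} to the halted procedure. The two laws of $g$ and the halted transcript are then within total variation distance $d\cdot3d^{-2}=3/d$.

For any event $F$ concerning $g$ and the first $j$ answers, $F\cap B^c$ is determined by $g$ and the halted transcript. Using superscripts to indicate the matrix, we obtain
\[
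\PR^{(t-1)}(F)\le\PR^{(t-1)}(F\cap B^c)+\PR^{(t-1)}(B)\le\PR^{(t)}(F)+3d^{-1}+\PR^{(t-1)}(B).
\]
This proves \eqref{eq:recursion}. Since $T\ge Q+1$, we may iterate it $Q$ times to get
\[
\varepsilon(T,Q)\le Q\,(3d^{-1}+2d^{-0.8})\le5d^{-0.55}.
\]

When the matrix is $A^{(T-1)}$, the output is independent of $g_{T+1}$. The event $|g_{T+1}'\hat\beta|>T|\hat\beta|$ then has probability at most $2e^{-T^2/2}\le d^{-0.55}$. Adding $\varepsilon(T,Q)$ gives the result for $A^{(T)}$. \EndPf

\subsection{Comparing the output with the optimum}

Let $\beta_*$ be the vector of least norm with $g_t'\beta_*=1$ for all $t\le T+1$. Let $U$ be the set of rows of $G$ that receive no shift. Let $\bar G_t$ be the average of the rows $G_{I_{t,l}}$ over $1\le l\le d$. With probability at least $1-d^{-1}$, all of the following hold.
\begin{enumerate}
\item[(a)] The positions $I_{t,l}$ are distinct. This fails with probability at most $(Td)^2/n$.
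\item[(b)] For every $\beta$, we have $\|G_U\beta\|_\infty\ge|\beta|/2$. This follows because the least singular value of $G_U$ is at least $\sqrt{\#U}/2$ with overwhelming probability.
\item[(c)] For every $t$, we have $|\bar G_t|\le2$. Given (a), $d|\bar G_t|^2$ has the $\chi^2_d$ distribution, and \eqref{eq:chi} applies.
\item[(d)] We have $|\beta_*|\le2\sqrt{(T+1)/d}$. This follows because the least singular value of $[g_1\cdots g_{T+1}]$ is at least $\sqrt d/2$ with overwhelming probability.
\item[(e)] We have $\|G\beta_*\|_\infty\le2\sqrt{\log n}\,|\beta_*|$. Since $\beta_*$ is independent of $G$, this fails with probability at most $2/n$.
\end{enumerate}

The residual of $\beta_*$ vanishes in row $0$, and $\mu_t'\beta_*=0$ for all $t$. By (d) and (e),
\begin{equation}\label{eq:opt}
\OPT_\infty\le\|G\beta_*\|_\infty\le\omega:=23\sqrt{T\log d/d}.
\end{equation}

Now put $r=\|A\hat\beta-b\|_\infty$ and $u_t=g_t'\hat\beta$. Row $0$ gives $|u_1-1|\le r$, and (b) gives $|\hat\beta|\le2r$. Averaging the $d$ rows shifted by $\mu_t$, and using (a) and (c), we find
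\[
\sqrt\theta\,|u_t-u_{t+1}|\le r+|\bar G_t|\,|\hat\beta|\le5r\qquad(1\le t\le T).
\]
On the event of Lemma~\ref{lem:chain}, we also have $|u_{T+1}|\le2Tr$. Summing along the chain and using $\theta\le1/8$,
\[
1\le r+\frac{5Tr}{\sqrt\theta}+2Tr\le\frac{7Tr}{\sqrt\theta}.
\]
It follows that
\begin{equation}\label{eq:final}
\|A\hat\beta-b\|_\infty\ge\frac{\sqrt{\log d}}{20\,T^{3/2}}\ge\frac{\sqrt d}{500\,T^2}\,\omega .
\end{equation}

The total probability of failure, including that of the simulated solves, is at most
\[
2N/d+6d^{-0.55}+d^{-1}\le d^{-1/2}.
\]
Since $T\le8(N\Lambda+\log d)$, equations \eqref{eq:opt} and \eqref{eq:final} prove the theorem with $c=1/32000$. Corollary~\ref{cor:general} follows because $\Lambda\le1+K$. \EndPf

\section{Proof of Corollary~\ref{cor:glm}}

Use the problem above, and write $\eta_i(\beta)=(A\beta-b)_i/\omega$ and $L=\log(2m)+1$. Suppose that $N\le c_Kd^{1/4}/\sqrt{\log d}$ for a small enough constant $c_K$, and that $d$ is large. By \eqref{eq:opt} and \eqref{eq:final}, with probability at least $1-d^{-1/2}$,
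\[
\max_i|\eta_i(\beta_*)|\le1,\qquad\max_i|\eta_i(\hat\beta)|\ge L+3 .
\]
Each design below consists of two copies of $A/\omega$, up to sign. A query to it is one query to $A$: in a solve, the weights of the two copies are added and divided by $\omega^2$. The last display therefore applies to algorithms for these problems too.

\medskip\noindent\textbf{Logistic regression.} For each $i$, take a response $0$ with linear predictor $\eta_i-L$ and a response $1$ with linear predictor $\eta_i+L$. The negative log-likelihood is
\[
\sum_i\big\{\log(1+e^{\eta_i-L})+\log(1+e^{-\eta_i-L})\big\}.
\]
At $\beta_*$ it is at most $2me^{1-L}=1$, while at $\hat\beta$ it is at least $3$.

\medskip\noindent\textbf{Poisson regression.} For each $i$, take two counts equal to $1$, with linear predictors $\eta_i$ and $-\eta_i$. The negative log-likelihood is $\sum_i2\cosh\eta_i$. At $\beta_*$ it is below $4m$, while at $\hat\beta$ it is at least $e^{L+3}>5m$.

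\medskip\noindent In both models the negative log-likelihood tends to infinity with $|\beta|$, so the maximum likelihood estimate exists.

\medskip\noindent\textbf{Linear inequalities.} The system $-2\le\eta_i(\beta)\le2$, for all $i$, is satisfied strictly by $\beta_*$ and is violated by $\hat\beta$. \EndPf

\end{document}
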